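\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title{\bf The smoothness of the flux in Glimm's theorem:\\ a sharp threshold for $2\times2$ systems\\ and blow up for gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly hyperbolic conservation laws whose flux does not have two bounded derivatives. For two equations, Glimm's existence theorem holds for every $C^{1,\alpha}$ flux with $\alpha>1/2$, without any assumption on the characteristic fields, and it fails for some $C^{1,1/2}$ flux. For three equations, no modulus of continuity of the Jacobian weaker than the Lipschitz one is sufficient, even for gas dynamics with a convex equation of state. The theorem also fails for a real fluid at a saturation state where the sound speed jumps.
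\end{abstract}

\noindent{\bf AMS Classification}: 35L65, 35L67, 35B44, 76N15.

\noindent{\bf Key words}: conservation laws, Glimm scheme, H\"older flux, Young integral, interaction potential, blow up, phase transition.

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{cl}
\dt U+\dx F(U)=0,\qquad U(0,x)=U^0(x),\qquad x\in\R,
\end{equation}
for a strictly hyperbolic system and data of small total variation. Glimm \cite{Gl} constructed a global weak solution such that
\begin{equation}\label{gl}
\TV U(t)\le C\,\TV U^0
\end{equation}
when $F$ is smooth and each field is genuinely nonlinear or linearly degenerate. The condition on the fields was later removed: see \cite{Liu,IL,Bi,BB}, and \cite{BM} for a quadratic interaction functional in the general case. Young and Szeliga \cite{YS} showed that uniform hyperbolicity cannot be dropped. Our aim is to examine the remaining hypothesis, the smoothness of $F$.

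For one equation a Lipschitz flux is enough \cite{Da}. For systems, the existence proofs just quoted use at least a bound on $D^2F$. This excludes the equation of state of a real fluid at a phase boundary, where the flux is only Lipschitz \cite{MP}. Correia, LeFloch and Thanh \cite{CLT} solved the Riemann problem for a class of Lipschitz fluxes. To our knowledge, it has remained open whether (\ref{gl}) holds for general systems with a Lipschitz or $C^{1,\alpha}$ flux. The works \cite{HJ,Gla} on $2\times2$ systems lower the regularity of the data, but keep a smooth flux.

The answer depends on the number of equations. For two equations we prove Glimm's theorem for all $C^{1,\alpha}$ fluxes with $\alpha>1/2$ (Theorem \ref{T1}), and we give a counterexample for $\alpha=1/2$ (Theorem \ref{T2}). For the three equations of gas dynamics we show that it fails for every modulus of continuity of $DF$ weaker than the Lipschitz one, and at phase boundaries (Theorem \ref{T3}). In the counterexamples there is no admissible solution in $L^\infty(0,T;BV)$, however small $T$ is.

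Section \ref{S2} presents the $2\times2$ system and its Riemann problem. In Section \ref{S3} we define the weight of a wave and estimate the interactions. Section \ref{S4} contains the existence theorem. Sections \ref{S5} and \ref{S6}, which can be read independently, contain the blow up results.

\section{The $2\times2$ system}\label{S2}

\subsection{General properties}

Fix $1/2<\alpha<1$. Let $U=(u,v)$, and let $F=(f,g)$ be $C^{1,\alpha}$ and strictly hyperbolic near $U=0$. After linear changes of $U$ and of $(t,x)$, we have $DF(0)={\rm diag}(0,1)$, and we may take $F(0)=0$. Replacing $F(U)$ by $F(rU)/r$ with $r$ small, and cutting off the nonlinear part outside the unit ball, we get
\begin{equation}\label{norm}
F(U)=(0,v)+(f^\circ,g^\circ)(U),\qquad \|Df^\circ\|_{C^\alpha(\R^2)}+\|Dg^\circ\|_{C^\alpha(\R^2)}\le\eps,
\end{equation}
with $\eps$ as small as we wish. Up to Section \ref{S4}, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\alpha$, and all waves lie in a small ball around $0$.

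The eigenvalues of $DF$ are denoted by $\lambda$ and $\lambda+\mu$. The first has the right eigenvector $(1,k)$. The second has the left eigenvector $l=(-k,1)$ and a right eigenvector $r_2$ with $l\cdot r_2=1$, whose first component is called $\rho$. The functions $\lambda,\ \mu-1,\ k,\ \rho$ are $O(\eps)$ in $C^\alpha$.

The change $x\mapsto t-x$, combined with the exchange of $u$ and $v$, preserves (\ref{norm}) and exchanges the two families. Hence each statement on 1-waves, described from their left state, has a counterpart on 2-waves, described from their right state.

For a function $e$ on a compact interval we set
$$\Var e=\sup_{s_0<\dots<s_n}\Big(\sum_i|e(s_{i+1})-e(s_i)|^{1/\alpha}\Big)^\alpha,\qquad\|e\|=\sup|e|+\Var e.$$
Then $\|e_1e_2\|\le\|e_1\|\,\|e_2\|$ and $\Var e\le\TV e$. Along a curve of length $\ell$, a $C^\alpha$ function $\Phi$ satisfies $\Var\Phi\le[\Phi]_\alpha\ell^\alpha$. Since $2\alpha>1$, Young's inequality \cite{Yo} gives, for $e_2$ Lipschitz,
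\begin{equation}\label{young}
\Var\Big(\int^{\,\cdot}e_1\,de_2\Big)\lesssim\|e_1\|\,\Var e_2 .
\end{equation}

Let $\psi=\conv\varphi$ be the convex envelope of a continuous function on a compact interval. The points where $\varphi=\psi$ are the \emph{contact points}, and the components of $\{\varphi>\psi\}$ are the \emph{gaps}. If $\varphi\in C^{1,\alpha}$, then $\psi'$ is constant on each gap and equals $\varphi'$ at interior contact points. Therefore $\|\psi'\|_{C^\alpha}\le\|\varphi'\|_{C^\alpha}$.

\begin{lemma}\label{env}
$\Var(\conv\varphi-\conv\tilde\varphi)\le\Var(\varphi-\tilde\varphi)$.
\end{lemma}

\begin{proof}
Let $d=\conv\varphi-\conv\tilde\varphi$. It suffices to consider points $s_0<\dots<s_n$ at which the increments of $d$ alternate strictly in sign. Move each peak to the leftmost maximum point of $d$ between its two neighbours, an end of the interval replacing a missing neighbour. Since $d$ is convex on the gaps of $\tilde\varphi$, the new point is a contact point of $\tilde\varphi$, so that $\varphi-\tilde\varphi\ge d$ there. Then move the valleys in the same way, to contact points of $\varphi$, where $\varphi-\tilde\varphi\le d$. The increments of $\varphi-\tilde\varphi$ at the new points dominate the original increments of $d$.
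\end{proof}

\subsection{The Riemann problem}

As in \cite{BB,Bi}, the wave curves come from a fixed point problem involving a convex envelope. We write it in conservative form, so that no eigenvector has to be differentiated.

Let $U_0=(a,v_0)$, let $0<|h|\le1$, and let $I$ be the interval with ends $a$ and $a+h$. To a function $V$ on $I$ we associate $U(s)=(s,V(s))$, the function $\varphi=f\circ U$, its convex ($h>0$) or concave ($h<0$) envelope $\psi$, and $\sigma=\psi'$. The change $(u,f)\mapsto(-u,-f)$ exchanges the two cases, so the proofs are written for $h>0$.

\begin{proposition}[1-waves]\label{wave}
There is a unique $V$ with $V(a)=v_0$, $\|V'\|_{C^\alpha}\le1$ and
\begin{equation}\label{wc}
d\,g(U)=\sigma\,dV\quad\hbox{on }I .
\end{equation}
It satisfies $\|V'\|_{C^\alpha}+\|\sigma\|_{C^\alpha}\lesssim\eps$. If $|U_0-U_*|+|h|\le H$, then
\begin{equation}\label{eig}
\|\sigma-\lambda(U_*)\|+\|V'-k(U_*)\|\lesssim\eps H^\alpha .
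\end{equation}
\end{proposition}

\begin{proof}
The set of competitors is complete for $\|\cdot\|$. Put
$$\mathcal TV(s)=v_0-g^\circ(U(s))+g^\circ(U_0)+\int_a^s\sigma\,dV.$$
Then $\|(\mathcal TV)'\|_{C^\alpha}+\|\sigma\|_{C^\alpha}\lesssim\eps$. Let $\delta$ denote the difference of the quantities attached to $V$ and $\tilde V$. Both $\delta g^\circ$ and $\delta\varphi$ are products of $\delta V$ by a function of norm $O(\eps)$, and
$$\sigma\,dV-\tilde\sigma\,d\tilde V=\sigma\,d\delta V+\tilde V'\,d\delta\psi.$$
By (\ref{young}) and Lemma \ref{env}, $\|\delta\mathcal TV\|\lesssim\eps\|\delta V\|$, so $\mathcal T$ is a contraction.

By Rolle's theorem, $\varphi'=\sigma$ at some point of $I$. There, (\ref{wc}) shows that $(1,V')$ is an eigenvector of $DF$ for the small eigenvalue $\sigma$. Hence $\sigma=\lambda(U)$ and $V'=k(U)$ at this point, and (\ref{eig}) follows.
\end{proof}

We call this curve the wave $\Gamma=\Gamma(U_0,h)$. For $h=0$ it is a point. By uniqueness, the part of a wave between two contact points is again a wave.

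For $\xi\in\R$, let $s(\xi)$ be the last point of $I$ where $\sigma\le\xi$, or $a$ if there is none. It is a contact point. Between contact points we have $[F]=\int\sigma\,dU$, where brackets denote increments. Therefore $U(s(x/t))$ is a weak solution of (\ref{cl}). Its jumps correspond to the gaps.

\begin{proposition}[admissibility]\label{adm}
These jumps satisfy Liu's condition. If the system has a $C^2$ entropy $\mathcal E$ with $D^2\mathcal E(0)>0$, and $\eps$ is small enough depending on $\mathcal E$, they satisfy the entropy inequality.
\end{proposition}

\begin{proof}
Let $(x,y)$ be a gap, with speed $\sigma$. By the implicit function theorem, the first Hugoniot curve of $U(x)$ is a $C^1$ graph $Y(s)=(s,w(s))$ for $x<s\le y$. Its speed $\varsigma(s)$ and its slope $w'$ are $O(\eps)$, and $Y(y)=U(y)$, $\varsigma(y)=\sigma$.

The function $g-\sigma v$ is constant along $U$ on the gap. Its value at $Y(s)$ exceeds this constant by $(\varsigma-\sigma)(w-V(x))$. Thus $|w-V|\lesssim|\varsigma-\sigma|(s-x)$. Since $\varphi\ge\psi$,
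$$(\varsigma-\sigma)(s-x)\ge f(Y(s))-f(U(s))\ge-C\eps|\varsigma-\sigma|(s-x).$$
This gives $\varsigma\ge\sigma$, which is Liu's condition.

Let $R(s)=\mathcal E(U(x))-\mathcal E(Y)-D\mathcal E(Y)(U(x)-Y)$. As in \cite{La}, the entropy production of the jump from $U(x)$ to $Y(s)$ has derivative $\varsigma'R$. Its value at $s=y$ is therefore $\int_x^y(\sigma-\varsigma)R'\,ds$. Now $R'=D^2\mathcal E(Y)\big(Y-U(x),Y'\big)\ge0$, because both vectors have direction $(1,O(\eps))$. So the production is nonpositive.
\end{proof}

For a wave $\Gamma$ and a reference state $U_*$, set
$$d(\Gamma)=V(a+h)-v_0,\qquad q_*(\Gamma)=l(U_*)\cdot\big([F]-\lambda(U_*)[U]\big),$$
the increments being taken between the ends of $\Gamma$. To compare two waves, we parametrize each of them by $\tau\in[0,1]$, with $u=a+h\tau$.

\begin{lemma}\label{lip}
Let $\Gamma(U_0,h)$ and $\Gamma(\tilde U_0,\tilde h)$ be two waves with $h\tilde h>0$, both satisfying $|U_0-U_*|+|h|\le H\le1$. Put $\eta=|U_0-\tilde U_0|+|h-\tilde h|$. Then
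$$\Var\delta v\lesssim\eps\eta,\qquad\Var\delta\big(\varphi-\lambda(U_*)u\big)\lesssim\eps H^\alpha\eta,\qquad|\delta q_*|\lesssim\eps H^{2\alpha}\eta .$$
\end{lemma}

\begin{proof}
Let $n=V'$. Given constants $\lambda,k$, set $y=v-ku$, $\chi=\psi-\lambda u$ and $q=g-\lambda v-k\chi$. By (\ref{wc}), $dq=(\sigma-\lambda)(n-k)\,du$, whence
\begin{equation}\label{dq}
d\delta q=(\sigma-\lambda)\,d\delta y+(\tilde n-k)\,d\delta\chi-(\sigma-\lambda)(\tilde n-k)\,d\delta u .
\end{equation}

First take $\lambda=k=0$. We have $\|\delta g-\delta v\|+\Var\delta\psi\lesssim\eps\|\delta U\|$ and $\|\delta U\|\lesssim\eta+\Var\delta v$. Then (\ref{dq}) and (\ref{young}) give $\Var\delta v\lesssim\eps(\eta+\Var\delta v)$. This is the first bound, and $\|\delta U\|\lesssim\eta$.

Now take $\lambda=\lambda(U_*)$, $k=k(U_*)$, and put $\kappa=\eps H^\alpha$. In the norm $\|\cdot\|$ we have $\delta F=DF(U_*)\delta U+O(\kappa\eta)$, that is,
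$$\delta F-\lambda\,\delta U=\delta y\,\big(f_v(U_*),\,g_v(U_*)-\lambda\big)+O(\kappa\eta).$$
The first component and Lemma \ref{env} give
$$\Var\delta\chi\le\Var\delta(\varphi-\lambda u)\lesssim\eps\Var\delta y+\kappa\eta.$$
The second gives $\Var\delta y\lesssim\Var\delta q+\eps\Var\delta\chi+\kappa\eta$. Finally (\ref{dq}), (\ref{eig}) and (\ref{young}) give
$$\Var\delta q\lesssim\kappa(\Var\delta y+\Var\delta\chi)+\kappa^2\eta.$$
Hence $\Var\delta y\lesssim\kappa\eta$ and $\Var\delta q\lesssim\kappa^2\eta$. It remains to notice that $q_*=q(1)-q(0)$.
\end{proof}

Both $d$ and $q_*$ tend to $0$ with $h$. So the bounds $|\delta d|\lesssim\eps\eta$ and $|\delta q_*|\lesssim\eps H^{2\alpha}\eta$ hold for all signs of $h,\tilde h$.

Let $d_1=d$, and let $d_2$ be its counterpart for 2-waves. The Riemann problem $(U_l,U_r)$ is solved by a 1-wave and a 2-wave as soon as
\begin{equation}\label{rp}
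U_l+\big(h_1,d_1(U_l,h_1)\big)=U_r+\big(d_2(U_r,h_2),h_2\big).
\end{equation}
By the contraction principle, (\ref{rp}) has a unique solution, and $|h_1|+|h_2|$ is comparable to $|U_r-U_l|$. A pair which satisfies (\ref{rp}) up to an error $z$ lies within $O(|z|)$ of this solution. Cutting a Riemann solution at any value of $x/t$ yields two Riemann solutions.

\section{Weights and interactions}\label{S3}

\subsection{A substitute for the Riemann invariants}

The parameter $h$ does not obey a quadratic interaction estimate. We measure waves instead with a differential form which is almost closed.

\begin{lemma}\label{form}
There are a continuous covector field $L_2=(0,1)+O(\eps)$ and a function $m=1+O(\eps)$ such that, for all $U,U_*$,
\begin{equation}\label{L}
\big|L_2(U)-m(U_*)\,l(U_*)\big(DF(U)-\lambda(U_*)\big)\big|\lesssim\eps|U-U_*| .
\end{equation}
Moreover, for every Lipschitz map $X:[0,1]^2\to\R^2$,
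\begin{equation}\label{stokes}
\Big|\oint_{\partial X}L_2\cdot dU\Big|\lesssim\eps\int|\det DX| .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Delta$ for increments from $U_*$ to $U$. We may assume $D=|U-U_*|\le1$. For $A,B\in C^\alpha$, with mollifications $A_j,B_j$ at scale $2^{-j}$, consider the paraproduct $\Pi=\sum_{j\ge0}A_j(B_{j+1}-B_j)$, as in \cite{Bo,GIP}. Up to the factor $C\|A\|_{C^\alpha}\|B\|_{C^\alpha}$, the increment of $(A_j-A(U_*))(B_{j+1}-B_j)$ is at most $2^{j(1-2\alpha)}D$ if $2^{-j}\ge D$, and at most $D^\alpha2^{-j\alpha}$ otherwise. Summing, and using that $B_0$ is Lipschitz, we get
$$|\Delta\Pi-A(U_*)\Delta B|\lesssim\|A\|_{C^\alpha}\|B\|_{C^\alpha}\,D.$$
Two such paraproducts give a function $\theta$, of size $O(\eps)$ in $C^\alpha$, with
$$\Delta\theta=\rho(U_*)\Delta k+\Delta\lambda/\mu(U_*)+O(\eps D).$$

Set $m=e^\theta$ and $L_2=m\mu\,l$. Apply the two covectors in (\ref{L}) to $(1,k(U))$: the results are $0$ and $m(U_*)\Delta\lambda\,\Delta k$. Apply them to $r_2(U)$: the results are $m(U)\mu(U)$ and $m(U_*)(\mu(U)+\Delta\lambda)(1+\rho(U)\Delta k)$. In both cases the difference is $O(\eps D)$, since $D^{2\alpha}\le D$.

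The second covector in (\ref{L}) is a gradient with respect to $U$. Hence every mollification of $L_2$ has curl $O(\eps)$ at the arbitrary point $U_*$. Stokes' formula gives (\ref{stokes}).
\end{proof}

Let $L_1=(1,0)+O(\eps)$ be the counterpart of $L_2$. The \emph{strength} of an $i$-wave is
$$S(\Gamma)=\Big|\int_\Gamma L_i\cdot dU\Big|.$$
Apply (\ref{stokes}) to the straight homotopy between two waves. With Lemma \ref{lip}, this shows that $S-|h|$ is $O(\eps)$-Lipschitz in $(U_0,h)$.

\subsection{A potential for waves of the same family}

Smooth interactions are usually measured by an area between envelopes \cite{Bi}. We need a version which sees every scale. For $\varphi$ continuous on $I$, let $\gamma_r(s)\ge0$ be the largest height of $\varphi(s)$ above a chord of $\varphi$ over an interval $[x,y]\subset I$ with $x\le s\le y$ and $y-x\le r$. Set
$$E_I(\varphi)=\int_0^\infty r^{\alpha-2}\int_I\gamma_r(s)\,ds\,dr .$$
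This functional is subadditive in $\varphi$, and it is unchanged when an affine function is added. The height $\gamma_r(s)$ is bounded by the oscillation of $\varphi$ on $[s-r,s+r]\cap I$. So H\"older's inequality gives $\int_I\gamma_r\lesssim\min(r,|I|)^\alpha|I|^{1-\alpha}\Var\varphi$. Since $1/2<\alpha<1$,
\begin{equation}\label{Elip}
|E_I(\varphi)-E_I(\tilde\varphi)|\lesssim|I|^\alpha\Var(\varphi-\tilde\varphi).
\end{equation}
A chord passing over a contact point is lowered if we stop it at this point. Hence $E_I(\varphi)$ is the sum of the $E_J(\varphi-\psi)$ over the gaps $J$.

For a wave, let $E(\Gamma)=E_I(\pm\varphi)$, with the sign of $h$. In the variable $\tau$, this is $|h|^\alpha E_{[0,1]}(\pm(\varphi-\lambda(U_*)u))$. Therefore, in the notation of Lemma \ref{lip} and for all signs,
\begin{equation}\label{Ewave}
0\le E(\Gamma)\lesssim\eps|h|^{1+2\alpha},\qquad|\delta E|\lesssim\eps H^{2\alpha}\eta .
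\end{equation}
The \emph{weight} of a wave is
$$W(\Gamma)=S(\Gamma)-E(\Gamma).$$
The function $W-|h|$ is $O(\eps)$-Lipschitz and vanishes for $h=0$. The weight is additive when a wave is cut at a contact point.

We now estimate the increase of $E$ when two intervals are joined. Let $\varphi$ be continuous on $[a,b]$ and let $a<c<b$. Let $\hat\psi$ be obtained by taking the convex envelope separately on $[a,c]$ and on $[c,b]$. Put
$$\bar\psi=\conv\varphi,\qquad G=\hat\psi-\bar\psi\ge0.$$
The function $\bar\psi$ is affine where $G>0$. So either $G\equiv0$, or $\{G>0\}$ is an interval containing $c$, at whose ends $\varphi=\hat\psi$. The function $G$ is convex on each side of $c$ and maximal at $c$. For $0<t<G(c)$, let $J_t=\{G>t\}$, and let $K_t$ be the smallest closed interval containing $J_t$ at whose ends $\varphi=\hat\psi$. We define
$$\Lambda=\int_0^{G(c)}|K_t|^\alpha\,dt .$$

\begin{lemma}\label{gain}
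$E_{[a,b]}(\varphi)\ge E_{[a,c]}(\varphi)+E_{[c,b]}(\varphi)+\Lambda/16$.
\end{lemma}

\begin{proof}
Let $\hat\gamma_r$ be computed separately on the two intervals. Then $\hat\gamma_r\le\gamma_r$ and $\hat\gamma_r\le\varphi-\hat\psi$. The chord over $K_t$ lies below $\bar\psi+t$. Thus $\gamma_r-\hat\gamma_r\ge(G-t)_+$ whenever $r\ge|K_t|$. Since $|K_t|$ is nonincreasing,
$$\int(\gamma_r-\hat\gamma_r)\,ds\ge\int_{\{t:\,|K_t|\le r\}}|J_t|\,dt .$$
Integrating in $r$, we see that the increase of $E$ is at least $\Lambda'=\int|J_t|\,|K_t|^{\alpha-1}dt$.

While an end of $J_t$ crosses a gap, it is an affine function of $t$. So the $\alpha$-th power of its distance to $c$ is, on average, at least half of that of the corresponding end of $K_t$. Adding the two ends and using H\"older's inequality,
$$\Lambda\le4\int|J_t|^\alpha dt\le4\,\Lambda'^{\,\alpha}\Lambda^{1-\alpha}.$$
Hence $\Lambda\le16\Lambda'$.
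\end{proof}

\subsection{Interaction estimates}

\begin{proposition}[same family]\label{same}
Let $\Gamma'=\Gamma(U_0,h')$ end at $U_1$, and let $\Gamma''=\Gamma(U_1,h'')$ and $\Gamma=\Gamma(U_0,h'+h'')$. Let $z$ be the distance between the final states of $\Gamma$ and $\Gamma''$. Then
$$\Delta:=W(\Gamma')+W(\Gamma'')-W(\Gamma)\ge0,\qquad z\lesssim\eps\Delta .$$
\end{proposition}

\begin{proof}
\emph{Opposite signs.} Let $\eta=\min(|h'|,|h''|)$. The parameters of $\Gamma$ lie within $O(\eta)$ of those of the larger incoming wave. The functions $d$ and $W-|h|$ are $O(\eps)$-Lipschitz and vanish for $h=0$. Hence $z\lesssim\eps\eta$ and $\Delta=2\eta+O(\eps\eta)$.

\emph{Same sign.} Let $\Gamma'$ and $\Gamma''$ lie over $[a,c]$ and $[c,b]$, and let $\hat V$ be their concatenation. Attach $\hat\psi,\bar\psi,G,\Lambda$ to the function $\hat\varphi(s)=f(s,\hat V(s))$. Let $V,\varphi,\psi,\sigma$ belong to $\Gamma$, and put $w=V-\hat V$. The differences of $f$ and $g$ between the two curves are $\bar fw$ and $\bar gw$, where $\bar f$ and $\bar g-1$ are $O(\eps)$ in $C^\alpha$. Subtracting the equations (\ref{wc}),
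$$\bar g\,w=\int_a^s\sigma\,dw+\int_a^s\hat V'\,d(\psi-\bar\psi)-\int_a^s\hat V'\,dG .$$
We remove the main part of the last term. With $k=k(U_1)$, write
$$w=\beta G+e,\qquad\beta=\frac{-k}{\bar g(c)-\sigma(c)}=O(\eps).$$
Then $e(a)=0$ and
\begin{gather}
\bar g\,e=\int_a^s\sigma\,de+\int_a^s\hat V'\,d(\psi-\bar\psi)+R,\label{eqe}\\
R=-\beta\big(\bar g-\bar g(c)\big)G+\beta\int_a^s\big(\sigma-\sigma(c)\big)\,dG-\int_a^s(\hat V'-k)\,dG .\nonumber
\end{gather}

We claim that $\|R\|\lesssim\eps\Lambda$. For the first term, use $G=\int\mathbf 1_{J_t}dt$ and $\|(\bar g-\bar g(c))\mathbf 1_{J_t}\|\lesssim\eps|J_t|^\alpha$. For the other two, note that $c$ cuts $K_t$ into two intervals, each of which carries a wave. By (\ref{eig}), $|\hat V'-k|\lesssim\eps|K_t|^\alpha$ on $K_t$, and the same bound holds for $|\sigma-\sigma(c)|$. The change of variable $t=G(s)$, on each side of $c$, shows that both integrals have total variation $O(\eps\Lambda)$.

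In the same way, with the constant $\theta=\beta\bar f(c)=O(\eps)$,
$$\varphi=\hat\varphi+\theta G+e_1,\qquad\|e_1\|\lesssim\eps(\|e\|+\Lambda).$$
The convex envelope of $\hat\varphi+\theta G$ is still $\bar\psi$, because $1+\theta>0$. Lemma \ref{env} gives $\Var(\psi-\bar\psi)\le\|e_1\|$. Now (\ref{eqe}) and (\ref{young}) yield $\|e\|\lesssim\eps(\|e\|+\Lambda)$. Hence
$$\|e\|+\|e_1\|\lesssim\eps\Lambda,\qquad z=|e(b)|\lesssim\eps\Lambda .$$

On each of the two intervals, the envelope of $\hat\varphi+\theta G$ is $\bar\psi+(1+\theta)G$. The height above it is still $\hat\varphi-\hat\psi$. Lemma \ref{gain}, applied to $\hat\varphi+\theta G$, and (\ref{Elip}) therefore give
$$E(\Gamma)\ge E(\Gamma')+E(\Gamma'')+(1+\theta)\Lambda/16-C\eps\Lambda .$$
Finally $\int G=\int|J_t|\,dt\le\Lambda$, so that (\ref{stokes}) gives
$$|S(\Gamma)-S(\Gamma')-S(\Gamma'')|\lesssim z+\eps\int|w|\lesssim\eps\Lambda.$$
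Thus $\Delta\ge\Lambda/32$ for small $\eps$.
\end{proof}

\begin{proposition}[different families]\label{trans}
Let a 2-wave $A$ from $U_l$ to $U_c$ be followed by a 1-wave $B$ from $U_c$ to $U_r$. Let $B',A'$ be the 1-wave and the 2-wave which solve the Riemann problem $(U_l,U_r)$. Then
$$|W(A')-W(A)|+|W(B')-W(B)|\lesssim\eps\,W(A)\,W(B).$$
\end{proposition}

\begin{proof}
Let $\eta=|h(A)|$ and $H=|h(B)|$. By symmetry we assume $\eta\le H$. The pair $(h(B),0)$ satisfies (\ref{rp}) up to $O(\eta)$. So $A'$ has size $O(\eta)$, and the parameters of $B$ and $B'$ differ by $O(\eta)$. By (\ref{Ewave}), the changes of $E$ are $O(\eps H\eta)$.

Orient the four waves from their left state to their right state, and take $U_*=U_l$. The two paths $A,B$ and $B',A'$ have the same ends. Hence (\ref{L}) and Lemma \ref{lip} give
$$\int_AL_2\cdot dU-\int_{A'}L_2\cdot dU=m(U_*)\big(q_*(B')-q_*(B)\big)+O(\eps H\eta)=O(\eps H\eta).$$

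The straight homotopy between $B$ and $B'$ has area $O(H\eta)$. Its two other sides are the segments joining the ends of $A$ and those of $A'$. On each of them $\int L_1\cdot dU=O(\eps\eta^2)$. This follows from the counterparts of (\ref{L}) and of the bound $|q_*|\lesssim\eps\eta^{1+2\alpha}$, with $U_*$ at an end of the segment. By (\ref{stokes}), $|S(B')-S(B)|\lesssim\eps H\eta$.
\end{proof}

\section{The global solution}\label{S4}

\subsection{Main result}

\begin{theorem}[Glimm's theorem for $\alpha>1/2$]\label{T1}
Let $F$ be a $2\times2$ flux of class $C^{1,\alpha}$ near $\bar U$, with $\alpha>1/2$. Assume that $DF(\bar U)$ has distinct real eigenvalues. There are $\delta_0,C>0$ with the following property. If
$$\sup|U^0-\bar U|+\TV U^0\le\delta_0,$$
then the Glimm approximations are defined for all $t\ge0$ and satisfy (\ref{gl}). For almost every sampling sequence, a subsequence converges in $L^1_{loc}$ to a global weak solution of (\ref{cl}) satisfying (\ref{gl}).

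If the system has a $C^2$ entropy with positive definite Hessian, $\delta_0$ can be chosen so that this solution satisfies the entropy inequality.
\end{theorem}

Let us make two comments.
\begin{itemize}
\item The eigenvalues may be nowhere differentiable, and of unbounded variation along the wave curves.
\item The theorem covers the $p$-system for every pressure law $p\in C^{1,\alpha}$ with $p'<0$ and $\alpha>1/2$.
\end{itemize}

\subsection{Decay of the functional}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $\alpha<1$ and (\ref{norm}). We use Glimm's staggered scheme \cite{Gl}, with the Riemann solutions of Section \ref{S2} and a fixed mesh ratio satisfying the CFL condition.

Two Riemann solutions $(A_1,A_2)$ and $(B_1,B_2)$ enter a diamond, and a Riemann solution $(C_1,C_2)$ leaves it. Put $P=W(A_2)W(B_1)$. First exchange $A_2$ and $B_1$ by Proposition \ref{trans}. Then merge the two 1-waves, starting from the left, and the two 2-waves, starting from the right. Let $\Delta_1,\Delta_2$ be the losses of weight given by Proposition \ref{same}, and let $\Delta=\Delta_1+\Delta_2$. The merged waves satisfy (\ref{rp}) up to $O(\eps\Delta)$. Since $W$ is Lipschitz,
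$$W(C_i)\le W(A_i)+W(B_i)-\Delta_i+C\eps(\Delta+P),\qquad i=1,2.$$

On a mesh curve, let $\mathcal W$ be the sum of all the weights. Let $\mathcal Q$ be the sum of the products $W(A)W(B)$, where $A$ is a 2-wave located to the left of the 1-wave $B$. The sampling cuts waves at contact points, which changes neither $\mathcal W$ nor $\mathcal Q$. Across the diamond, $\mathcal W$ increases by at most $-\Delta+2C\eps(\Delta+P)$, and $\mathcal Q$ by at most $-P+C\eps(\Delta+P)\mathcal W$.

For small $\eps$, the functional $\mathcal W+\mathcal Q$ is thus nonincreasing as long as $\mathcal W$ is small. Now $\mathcal Q\le\mathcal W^2$, $\mathcal W$ is comparable to the total variation, and the state at $x=-\infty$ does not change. By induction on the mesh curves, the approximations stay near $\bar U$ and satisfy (\ref{gl}).

The last step is classical and uses no smoothness of $F$; see \cite{Gl,La} or \cite[Chap.~XIII]{Da}. Under a uniform $BV$ bound, the approximations are compact in $L^1_{loc}$. Along a sequence of meshes, the sampling errors on $U$, and on any given Lipschitz function of $U$, tend to zero in distributions for almost every sampling sequence. So the limit is a weak solution, and it inherits the entropy inequality from Proposition \ref{adm}.
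\end{proof}

\section{Blow up at the exponent $1/2$}\label{S5}

\subsection{Main result}

We consider a triangular system
\begin{equation}\label{tri}
\dt u+\dx f(u)=0,\qquad\dt v+\dx g(u,v)=0,\qquad|f'|\le\tfrac1{10},\quad|g_v-1|\le\tfrac1{10}.
\end{equation}
A bounded weak solution in $L^\infty(0,T;BV)$ is locally $BV$ in $(t,x)$, and its variation is bounded at every time. We call it \emph{admissible} if $\mathcal H^1$-almost all its jumps satisfy Liu's condition. Here this is Oleinik's condition for $f$ if $[u]\ne0$, and for $g(u,\cdot)$ if $[u]=0$.

\begin{theorem}\label{T2}
There is a system (\ref{tri}) with flux in $C^{1,1/2}(\R^2)$ and the following property. For every $\delta_0>0$ there are continuous data, with $\sup|U^0|+\TV U^0<\delta_0$, which have no admissible solution in $L^\infty(0,T;BV)$ for any $T>0$. For almost every sampling sequence, the Glimm approximations do not remain bounded in this space as the mesh size tends to zero.
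\end{theorem}

A linearly transported unknown will be amplified by waves of the other family, in patterns which accumulate at a point. This device was used in \cite{BGJ,BCGJ}, with smooth fluxes and data outside $BV$. Here the amplification comes from the failure of (\ref{young}) at $\alpha=1/2$, already observed in \cite{Yo}.

\subsection{A mechanism to increase the variation}

Let $I_n=[2^{-n-1},2^{-n}]$. Fix a nonzero smooth function $0\le\zeta_n\le1$ supported in the interior of $I_n$, and a cut-off $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Set
\begin{align*}
f'(u)=\lambda(u)&=\sum_n\sum_{\nu\in\mathcal N_n}\nu^{-1/2}\zeta_n(u)\cos\nu u,\\
g(u,v)&=v-\sum_n\sum_{\nu\in\mathcal N_n}\nu^{-1/2}\zeta_n(u)\sin(\nu u)\,v\,\chi(\nu v).
\end{align*}
The sets $\mathcal N_n$ are finite. The frequencies are chosen one after another, each at least four times the previous one, and at least $\|\zeta_n\|_{C^2}$. The contribution of $\nu$ to $DF$ has size $O(\nu^{-1/2})$ and Lipschitz constant $O(\nu^{1/2})$. Hence $F\in C^{1,1/2}$, and the bounds in (\ref{tri}) hold if the first frequency is large.

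For $u\in I_n$ the flux is smooth. If also $|v|\le\eta_n:=1/\max\mathcal N_n$, then $g=(1+b(u))v$ is linear in $v$. Put $\mu=1+b-\lambda$, and let $m>0$ solve $\mu m'+b'm=0$. Smooth solutions in this range satisfy
\begin{equation}\label{tr}
\big(\dt+(1+b(u))\dx\big)\frac v{m(u)}=0 .
\end{equation}
Since $\mu=1$ at both ends of $I_n$, the \emph{amplification factor} $R_n=m(2^{-n})/m(2^{-n-1})$ is given by
$$\log R_n=-\int_{I_n}\frac{b'}\mu\,du=-\int_{I_n}\frac{\lambda'}\mu\,du .$$

\begin{lemma}
The sets $\mathcal N_n$ can be chosen so that $R_n\ge4^n$.
\end{lemma}

\begin{proof}
When a large frequency $\nu$ is added to $\mathcal N_n$, the integrand $-\lambda'/\mu$ increases by
$$\nu^{1/2}\frac{\zeta_n}\mu\sin\nu u+\frac{\zeta_n^2}{\mu^2}\sin\nu u\,(\sin\nu u+\cos\nu u)+O(\nu^{-1/2}).$$
As $\nu\to\infty$, the integral of this expression tends to $\frac12\int\zeta_n^2/\mu^2$. So each new frequency can be made to add at least $\frac14\int\zeta_n^2$ to $\log R_n$.
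\end{proof}

\subsection{Blow up of the variation}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{One block.} Since $\int_1^\infty dx/x$ diverges, there are $X>1$ and a smooth nondecreasing $u^0$ such that $u^0=2^{-n-1}$ for $x\le1$, $u^0=2^{-n}$ for $x\ge X$, and $|\dx\lambda(u^0)|\le1/(10x)$ for $x\ge1$. In the region $x\ge0.4\,t$, the entropy solution $u$ at time $t$ depends only on the data on $[0.3\,t,\infty)$. There $t|\dx\lambda(u^0)|\le1/3$, so $u$ is smooth in this region.

Take $v^0\in C_c^\infty(0,1)$ with $\TV v^0=2^{-n}$ and $\sup|v^0|$ very small. Then (\ref{tr}) defines a smooth solution $\tilde v$, with $|\tilde v|\le\eta_n$, supported in $0.9\,t\le x\le1+1.1\,t$. At $t=2X$ its support lies in $[1.8X,3.2X]$, where $u=2^{-n}$. Therefore
\begin{equation}\label{big}
\TV\tilde v(2X)=R_n\TV v^0\ge2^n.
\end{equation}

\emph{Uniqueness.} Let $n\ge10$, and consider an admissible solution with these data on $[-nX,nX]$. We work in the triangle $|x|\le nX-2t$. By Vol'pert's chain rule and Kruzhkov's theorem (see \cite{Da}), the first component is $u$. Let $v$ be the second, and set $z=v-\tilde v$, $Z=g(u,v)-g(u,\tilde v)$. These $BV$ functions satisfy $\dt z+\dx Z=0$, have the same sign, and $0.9|z|\le|Z|\le1.1|z|$.

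By the chain rule, the measure $\dt|z|+\dx|Z|$ is carried by the jumps at which $z$ changes sign. If $[u]\ne0$, the speed $\sigma$ of the jump satisfies $|\sigma|\le0.1$. Then $Z-\sigma z$ has the sign of $z$ and does not jump, so the sign does not change. If $[u]=0$, Oleinik's condition makes the contribution nonpositive. Integrating on the triangle, we get $v=\tilde v$.

\emph{Assembling the blocks.} For $n\ge n_0$, send the interval $[-nX,nX]$ of the $n$-th block onto $I_n$ by an affine map, and rescale $t$ by the same factor. Extend the data by constants. They are continuous, and $\sup|U^0|+\TV U^0=O(2^{-n_0})$. By (\ref{big}), an admissible solution would have variation at least $2^n$ at times $t_n\to0$. This is a contradiction.

\emph{The Glimm scheme.} For a fixed mesh ratio and large $n$, the numerical domain of determinacy of the block contains the support of $\tilde v$ up to time $2X$. In this domain the approximation of $u$ is nondecreasing, with values in $I_n$. As long as $|v|\le\eta_n$, the 2-waves are contact discontinuities. Any part of a 1-wave multiplies $v$ by a positive factor at most $e^{c_n[u]}$, where $c_n$ depends only on the flux. So $\sup|v|e^{-c_nu}$ does not increase, and $|v|\le\eta_n$ persists if $\sup|v^0|$ is small enough.

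With a uniform $BV$ bound, a limit would be a weak solution whose first component is entropic, and whose jumps with $[u]=0$ are contact discontinuities in this domain. It would be admissible there, and the same argument would give (\ref{big}) for every large $n$.
\end{proof}

\section{Blow up for gas dynamics}\label{S6}

\subsection{Assumptions and main result}

We now use the notation of gas dynamics. In Lagrangian coordinates, $U=(v,u,e+u^2/2)$ satisfies
\begin{equation}\label{euler}
\dt v-\dx u=0,\qquad\dt u+\dx p=0,\qquad\dt(e+u^2/2)+\dx(pu)=0 .
\end{equation}
The internal energy $e(v,s)$ is given on an open rectangle $\mathcal R$, and $p=-e_v$. The characteristic speeds are $0$ and $\pm Z$, where $Z=\sqrt{-p_v}$ is the acoustic impedance. We make two assumptions.
\begin{itemize}
\item[(H1)] $e$ is $C^1$ with $e_s>0$, $p$ is locally Lipschitz, and $p_v$ is locally bounded above by a negative constant.
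\item[(H2)] There are two sequences $(v_n^\pm,s_n^\pm)$ with the same limit $(v_*,s_*)\in\mathcal R$, such that $p(v_n^+,s_n^+)=p(v_n^-,s_n^-)$. The energy is smooth near each of these points, $p_{vv}$ is bounded on the two sequences, and
$$\frac{|Z_n^+-Z_n^-|}{d_n}\to\infty,\qquad d_n=|v_n^+-v_n^-|+|s_n^+-s_n^-| .$$
\end{itemize}
By an \emph{entropy solution} we mean a bounded weak solution, with $(v,s)$ in a compact subset of $\mathcal R$, such that $s(t,x)\ge s(0,x)$ almost everywhere. This is weaker than the usual inequality $\dt s\ge0$.

\begin{theorem}\label{T3}
Assume (H1) and (H2). For every $\delta_0>0$ there are data with $\TV U^0<\delta_0$, equal to the state $(v,u,s)=(v_*,0,s_*)$ outside $[0,\delta_0]$, for which (\ref{euler}) has no entropy solution in $L^\infty(0,T;BV)$ for any $T>0$.
\end{theorem}

The assumptions hold in the following two situations.
\begin{itemize}
\item \emph{Saturation.} Suppose that (H1) holds and that $e$ is smooth up to a smooth curve $\Sigma$ from each side. Suppose that, at a point of $\Sigma$, $Z$ jumps and $p$ has a nonzero derivative along $\Sigma$. This is the usual situation at a liquid--vapour boundary \cite{MP}. The isobar through the point crosses $\Sigma$, and (H2) holds with points of this isobar taken on the two sides.

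\item \emph{Any modulus weaker than Lipschitz.} Let $\omega$ be a concave modulus of continuity with $\omega(r)/r\to\infty$ as $r\to0$. Choose $r_n<2^{-n}$ with $2^{-n}\omega(r_n)/r_n\to\infty$. Let $\Theta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\gamma>1$, take
$$e=v^{1-\gamma}\exp(s)+\Phi(v),\qquad\Phi''(v)=\sum_{n\ge1}2^{-n}\omega(r_n)\,\Theta\Big(\frac{v-1-2^{-n}}{r_n}\Big).$$
Then $DF$ has locally the modulus $C\omega$, the pressure is strictly convex in $v$, and $-s$ is a $C^2$ entropy with positive definite Hessian. Condition (H2) holds with $v_n^-=1+2^{-n}$ and $v_n^+=v_n^-+r_n$, on the isobar through $(1,0)$. If $\omega(r)=r|\log r|$ near $0$, the flux is $C^{1,\alpha}$ for every $\alpha<1$.
\end{itemize}

\subsection{Sound in a layered medium}

Fix a pair in (H2), with common pressure $p_n$, labelled so that $Z^+>Z^-$. Set
$$r=\frac{Z^+-Z^-}{Z^++Z^-},\qquad\tau=\sqrt{1-r^2},\qquad N=\lceil K/r\rceil,$$
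where $K$ is a large parameter. The number $r$ stays away from $1$, and $Nd_n\to0$ as $n\to\infty$ for fixed $K$. The constants $c,C$ below do not depend on the pair or on $K$. The constants $C_K$ do not depend on the pair.

We use layers of equal travel time, as in \cite{Go}. Layer $j$ carries the state $(v^+,s^+)$ for even $j$ and $(v^-,s^-)$ for odd $j$, with impedance $Z_j$. It is the interval $j<y<j+1$, where $dx=Z_j\,dy$. Put
$$w^\pm=Z_j^{-1/2}(p-p_n)\pm Z_j^{1/2}u.$$
In linear acoustics, $w^\pm$ travel at the speeds $\pm1$ in $y$. At $y=j$, the continuity of $u$ and $p$ reads
\begin{equation}\label{scat}
w^+_{out}=\tau w^+_{in}-(-1)^jr\,w^-_{in},\qquad w^-_{out}=(-1)^jr\,w^+_{in}+\tau w^-_{in}.
\end{equation}
So the sup norm of $w^\pm$ is multiplied by at most $1+r$ per unit of time, and by at most $C_K$ up to time $N$.

Let $\phi$ be an even $1$-periodic profile. There are linear solutions which take, at each integer time $m$, the form $w^+=A_j^m\phi(y)$, $w^-=(-1)^jB_j^m\phi(y)$ in layer $j$. By (\ref{scat}), the vectors $Y_j^m=(A_j^m,B_j^m)$ obey
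\begin{equation}\label{walk}
A_j^{m+1}=\tau A_{j-1}^m-rB_j^m,\qquad B_j^{m+1}=-rA_j^m-\tau B_{j+1}^m .
\end{equation}
This evolution is unitary in $\ell^2$, but it is dispersive.

\begin{lemma}\label{disp}
For $K$ large, (\ref{walk}) has a real solution with $Y^0$ supported in $|j|\le N$ and
$$\|Y^0\|_{\ell^\infty}\le C,\qquad\|Y^0\|_{\ell^1}\le C/r,\qquad\|Y^N\|_{\ell^1}\ge c\sqrt K/r .$$
\end{lemma}

\begin{proof}
On the mode $\exp(ij(\pi/2+\kappa))$, one step of (\ref{walk}) acts as the matrix
$$-i\left[\tau\cos\kappa\ {\rm Id}-i\begin{pmatrix}\tau\sin\kappa&r\\r&-\tau\sin\kappa\end{pmatrix}\right].$$
It has the eigenvalue $-i\exp(-i\Omega)$, where $\cos\Omega=\tau\cos\kappa$ and $\sin\Omega=(r^2+\tau^2\sin^2\kappa)^{1/2}$. For $\kappa=r\zeta$ with $|\zeta|\le1$, a unit eigenvector $\xi(\zeta)$ has derivatives bounded uniformly in $r$. Also
$$\Omega''(\kappa)=\tau r^2\cos\kappa/\sin^3\Omega\ge c/r.$$
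Fix a nonzero $\chi\in C_c^\infty(-1,1)$, and consider the solution
$$X_j^m=i^{\,j-m}\int\exp\big(ijr\zeta-im\Omega(r\zeta)\big)\,\xi(\zeta)\chi(\zeta)\,d\zeta .$$
Integration by parts gives $|X_j^0|\le C(1+r|j|)^{-2}$, and Parseval's identity gives $\|X^0\|_{\ell^2}^2=c/r$. Van der Corput's lemma gives $\|X^N\|_{\ell^\infty}\le C(Nr)^{-1/2}\le CK^{-1/2}$.

Let $Y^0$ be the restriction of $X^0$ to $|j|\le N$. For $K$ large, unitarity yields
$$c/r\le\|Y^0\|_{\ell^2}^2=\langle Y^N,X^N\rangle\le CK^{-1/2}\|Y^N\|_{\ell^1}.$$
The real part or the imaginary part of $Y$ is the required solution.
\end{proof}

\subsection{A solution with growing variation}

A very oscillating profile has a sizeable variation with a tiny amplitude. Each layer then stays in a region where the equation of state is smooth.

\begin{proposition}\label{block}
For $K$ large there is $a_K>0$ with the following property. For $0<a\le a_K$ and any pair with $Nd_n\le a$, system (\ref{euler}) has a solution on $[0,N]\times\R$, equal to $(v^+,0,s^+)$ for large $|x|$, such that
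$$\TV U(0)\le Ca,\qquad\TV U(N)\ge c\sqrt K\,a .$$
Its entropy $s=s(x)$ has finitely many jumps, $u$ and $p$ are Lipschitz, and $e$ is smooth near the closure of its range.
\end{proposition}

\begin{proof}
Give the state $(v^+,s^+)$ to all the layers with $|j|>4N$. Up to time $N$, this does not affect the linear solution of Lemma \ref{disp}. Take its initial data, with the profile
$$\phi(y)=\frac{ar}M\,\phi_0(My).$$
Here $\phi_0\ge0$ is smooth, even and $1$-periodic, vanishes near the integers, and has maximum $1$. The integer $M$ is chosen last. Then $\TV U(0)\le C(a+Nd_n)\le Ca$.

In each layer we must solve
$$\dt p+Z(p)^2\dx u=0,\qquad\dt u+\dx p=0,$$
with $u$ and $p$ continuous at the interfaces. The data are constant near the interfaces. By \cite{LY}, this noncharacteristic problem has a local classical solution. It extends as long as its $C^1$ norm is bounded and its values stay in a compact set where the coefficients are smooth.

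Assume for the moment that $|p-p_n|$ is small enough, depending on the pair, to ensure the following. In each layer $Z(p)$ is smooth with $|Z'(p)|\le C$, the speeds in $y$ are less than $2$, and the reflection coefficients computed with $Z(p)$ are at most $2r$.

\emph{Derivatives.} Let $D(t)$ be the sup norm of the two quantities $Z(p)^{-1/2}\dt p\pm Z(p)^{1/2}\dt u$. Their derivatives along the characteristics are bounded by $CD^2$. At the interfaces they satisfy (\ref{scat}) with the current coefficients, since $\dt u$ and $\dt p$ are continuous. Crossing a layer takes more time than $1/2$, so
$$D(t')\le(1+2r)\Big(D(t)+C\int_t^{t'}D^2\Big),\qquad t\le t'\le t+\tfrac12.$$
Hence $D(t)\le C_K\big(D(0)+\int_0^tD^2\big)$ for $t\le N$. As $D(0)\le Car$ and $Nr\le K+1$, we get $D\le C_Kar$ if $a_K$ is small.

\emph{Amplitude.} The functions $w^\pm$ solve the linear problem, with a source bounded by $C|p-p_n|\,|\dt p|$. By Duhamel's formula,
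$$\sup|w^\pm-w^\pm_{lin}|\le C_K\,N\,ar\sup|w^\pm|\le C_K\,a\sup|w^\pm|.$$
Decreasing $a_K$, we obtain
$$\sup|w^\pm|\le C_K\,ar/M,\qquad\sup|w^\pm-w^\pm_{lin}|\le C_K\,a^2r/M .$$
For $M$ large, this justifies the assumption on $|p-p_n|$ by continuity. So the solution exists up to time $N$.

\emph{Variation.} At time $N$, in layer $j$, the linear solution has $M$ oscillations of height comparable to $ar|Y_j^N|/M$. Only $O(N)$ layers are involved. Comparing the two solutions at the extrema of these oscillations, and using that $p$ is Lipschitz in $U$,
$$C\,\TV U(N)\ge ar\|Y^N\|_{\ell^1}-C_KNa^2r\ge a\big(c\sqrt K-C_Ka\big).$$
We conclude by decreasing $a_K$ once more.
\end{proof}

The next lemma is a variant of the relative entropy method of Dafermos and DiPerna (see \cite{Da}). It does not require strict convexity of $e$ in $(v,s)$, which fails in a two-phase region.

\begin{lemma}\label{ws}
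Let $U$ be an entropy solution. There is $c_0$, depending only on a compact rectangle containing the values of $(v,s)$ and $(\bar v,\bar s)$, with the following property. If a solution $\bar U$ has the regularity stated in Proposition \ref{block} and the same data as $U$ on $(x_1,x_2)$, then $U=\bar U$ for $x_1+c_0t<x<x_2-c_0t$, as long as both are defined.
\end{lemma}

\begin{proof}
Set
$$\mathcal H=\tfrac12(u-\bar u)^2+e(v,s)-e(\bar v,\bar s)+\bar p\,(v-\bar v).$$
In the region considered, $s\ge\bar s$. So (H1) gives $\mathcal H\ge c'\big((u-\bar u)^2+(v-\bar v)^2+s-\bar s\big)$, and $|(p-\bar p)(u-\bar u)|\le c_0\mathcal H$. Multiplying (\ref{euler}) by the Lipschitz functions $\bar p,\ -\bar u,\ 1$, we find
$$\dt\mathcal H+\dx\big((p-\bar p)(u-\bar u)\big)=-\dx\bar u\,\big(p-\bar p+\bar Z^2(v-\bar v)\big).$$
We have $p(v,s)-p(v,\bar s)=O(s-\bar s)$. Since $e$ is smooth near the range of $\bar U$, we also have $p(v,\bar s)-\bar p+\bar Z^2(v-\bar v)=O((v-\bar v)^2)$. The right hand side is thus $O(\mathcal H)$, with a constant depending on $\bar U$. Gronwall's lemma gives $\mathcal H=0$.
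\end{proof}

\subsection{Blow up of the variation}

\begin{proof}[Proof of Theorem \ref{T3}]
For each $m\ge m_0$, take $K=16^m$ and $a\le a_K$ such that $2^{-m}/a$ is an integer. Choose a pair with $Nd_n\le a$, within $2^{-m}$ of $(v_*,s_*)$. Place $2^{-m}/a$ copies of the solution of Proposition \ref{block} side by side, far enough apart not to interact before time $N$. The resulting solution has variation at most $C2^{-m}$ initially, and at least $c\,2^m$ at the final time.

Rescale $(t,x)$ so that this final time $t_m$ is at most $4^{-m}$, and so that the perturbation stays in an interval of length $4^{-m}$ at the centre of $(2^{-m-1},2^{-m})$. Use these data on $(2^{-m-1},2^{-m})$, and the state $(v_*,0,s_*)$ outside $(0,2^{-m_0})$. The total variation is $O(2^{-m_0})$.

Let $U$ be any entropy solution with these data. The speed $c_0$ in Lemma \ref{ws} does not depend on $m$. Hence, for large $m$, $U$ coincides with the $m$-th solution on the whole perturbed interval at time $t_m$. So $\TV U(t_m)\ge c\,2^m$ with $t_m\to0$, and $U\notin L^\infty(0,T;BV)$.
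\end{proof}

\section{Conclusion}

We end with some remarks on the scope of these results.
\begin{itemize}
\item In the H\"older scale, Glimm's estimate holds for all strictly hyperbolic $2\times2$ systems with $C^{1,\alpha}$ flux if and only if $\alpha>1/2$. For three equations it fails for every $\alpha<1$. The same is true for larger systems, by adding uncoupled transport equations.
\item Theorem \ref{T1} is an existence result. We have proved Liu's condition for the Riemann solutions used in the scheme, but not for the jumps of the limit. Uniqueness and $L^1$ stability are not addressed.
\item Theorem \ref{T3} does not exclude bounded entropy solutions outside $L^\infty(0,T;BV)$. It shows that no approximation consistent with the entropy inequality can satisfy (\ref{gl}) near a saturation state.
\end{itemize}
The counterexamples may be compared with earlier ones.
\begin{itemize}
\item The blow up of Jenssen \cite{Je} needs data of large variation, and that of \cite{YS} needs a lack of uniform hyperbolicity. Here the variation is arbitrarily small and the speeds are uniformly separated.
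\item Rough coefficients are known to destroy observability and dispersive estimates for the linear wave equation \cite{CZ,BIZ}. In Section \ref{S6} the rough medium is part of the solution. It is made of contact discontinuities whose total strength is arbitrarily small.
\end{itemize}

\end{document}
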